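\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,framed,xspace,microtype}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}{Condition}

\newcommand{\veps}{\varepsilon}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\look}{\texttt{greedy-lookahead}\xspace}

\title{A greedy $14/9$-approximation for Euclidean $k$-medians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper analyzes a greedy clustering procedure which carries a fractional solution as an
estimate of the centers still to come. Each round discards part of that solution, usually in
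exchange for a new center, so as to minimize a potential. In Euclidean space of arbitrary
dimension, the following guarantees hold in expected polynomial time.
\begin{itemize}
\item For $k$-medians with at most $k$ centers, the approximation factor is
  $14/9+\veps\approx1.556+\veps$, whether the centers are unrestricted or must come from a given
  set. The best previous factor was $1.71955$.
\item With $k+t$ centers, the factor is $1+\frac59e^{-t/k}+\veps$.
\item For facility location with arbitrary opening costs, the factor is $1.38$, and the algorithm
  is deterministic. The best previous factor was $1.4561$.
\end{itemize}
The main new ingredient is a rule for replacing fractional centers. Every point using a fractional
center nominates a replacement, and some nominee serves these points, in total, much better than the
triangle inequality suggests.
\end{abstract}

\section{Introduction}

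Let $X\subseteq\bbR^d$ be a collection of $n$ data points, and let $\cY\subseteq\bbR^d$ be the
permitted centers, either a finite set or the whole space. Writing $D(x,y):=\|x-y\|_2$, the
Euclidean $k$-medians problem asks for $C\subseteq\cY$ with $|C|\le k$ minimizing
\[
  \phi_X(C)\ :=\ \sum_{x\in X}\min_{c\in C}D(x,c)\,.
\]
Denote the optimal value by $\opt_k$. Both $k$ and $d$ are part of the input.

If extra centers are allowed, then greedy selection essentially settles the problem:
\citet{HT16} showed that $\cO(k\log(1/\veps))$ greedily added centers bring a constant-factor
solution within $1+\veps$ of $\opt_k$. The harder question is what can be done with $k$ centers.
In general metrics the answer is now known to be $1+2/e\approx1.736$ \citep{JMS02,OAI26}.
Euclidean instances ought to be much easier, since the strongest lower bound is $1.07$, or $1.27$
under the Johnson Coverage Hypothesis, and is smaller still when $\cY=\bbR^d$ \citep{CKL22}.
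Yet the best Euclidean algorithm, due to \citet{BGH26b}, has factor $1.71955$, barely below
$1+2/e$.

The algorithm here is again greedy, but it judges a center by the cost that would remain if the
rest of the budget were spent fractionally. This leads to the following results.

\paragraph{Results for $k$-medians.}
Fix any $\veps>0$.
\begin{itemize}[leftmargin=*]
\item At most $k$ centers with cost at most $(14/9+\veps)\opt_k$ can be found in expected
  polynomial time (cf.~Theorem~\ref{thm:main}). This closes more than a third of the gap between
  $1.71955$ and $1.27$.
\item With $k+\cO_\veps(1)$ centers, the same factor holds against the standard linear program
  (cf.~the proof of Theorem~\ref{thm:main}). With $k+t$ centers, the factor against $\opt_k$ drops
  to $1+\frac59e^{-t/k}+\veps$ (cf.~Corollary~\ref{cor:bi}).
\end{itemize}
The exponent of the running time depends on $\veps$. The constant $14/9$ is not claimed to be
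optimal, and nothing is claimed for $k$-means.

\paragraph{Results for facility location.}
Here $\cY$ is finite, each $c\in\cY$ has an opening cost $o_c\ge0$, and the objective is
$\sum_{c\in C}o_c+\phi_X(C)$.
\begin{itemize}[leftmargin=*]
\item There is a deterministic polynomial-time $1.38$-approximation
  (cf.~Theorem~\ref{thm:ufl}). The threshold for general metrics is approximately $1.463$
  \citep{GK99,OAI26,HMM26}, and the best previous Euclidean factor was $1.4561$ \citep{BGH26b}.
\end{itemize}

\paragraph{Related works.}
The Euclidean $k$-medians factors $2.633$ \citep{ANSW20} and $2.406$ \citep{CEMN22} were overtaken
by the factor $2+\veps$ for general metrics \citep{CGLSS25}, which was in turn improved by
\citet{BCF26} and \citet{OAI26}.

The closest work is the iterative rounding of \citet{BGH26a,BGH26b}. It opens a random fractional
center $h$, and closes each fractional center $c$ whose nearest unit of fractional mass contains
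$h$. Several ingredients below are theirs: the balance between opening and closing, the per-point
potential~\eqref{eq:P}, the use of a positive semidefinite kernel to verify a pairwise inequality,
the reduction to a constant grid, and an exponential function to control the number of centers.
\citet{HMM26} open facilities one at a time, deterministically, under a related potential. The
grid reduction is quoted in the form given by \citet{OAI26}, and surplus centers are removed with
the reduction of \citet{LS16}.

The new part is the choice of which centers replace $c$. The Euclidean analysis of \citet{BGH26b}
bounds the distance from a point $x$ to the replacement by $D(x,c)+D(c,h)$, as though $h$ lay
directly behind $c$. Their sufficient condition fails for every factor below
$1+1/\sqrt2\approx1.707$, as is seen by giving $x$ many fractional centers in orthonormal
directions. Here replacements are selected on behalf of all points using $c$, and the bound
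on their new distances holds only in total (cf.~Lemma~\ref{lem:nominate}). Averaging over a
cluster to beat the triangle inequality is familiar from $k$-means \citep{KMN04,ACC26}, and the
inverse-distance weights used in the averaging recall the iteration of \citet{W37}.

\paragraph{Organization.}
Section~\ref{sec:greedy} gives the greedy method and a condition under which it succeeds.
Section~\ref{sec:euclid} establishes this condition in Euclidean space and derives the results.
Quoted theorems are collected in Appendix~\ref{app:tools}.

\paragraph{Notation.}
Write $[N]:=\{1,\dots,N\}$ and $[r]_+:=\max\{r,0\}$, let $\|\cdot\|$ be the Euclidean norm, and
set
\[
  \rho\ :=\ 14/9\,.
\]
Inputs are rational. Square roots and exponentials are evaluated to polynomially many bits. The
algorithms run for polynomially many rounds and their guarantees have additive slack, so the
resulting errors are not tracked.

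\section{Greedy method}
\label{sec:greedy}

In this section $\cY$ is finite. Fix an integer $N\ge1$. A \emph{token} is a labeled copy of a
point of $\cY$, and stands for $1/N$ of a center. The input is a set $Z_0$ of at least $N$ tokens.
Let $F_x^0$ consist of the $N$ tokens nearest to $x$, with ties broken arbitrarily, and set
\[
  V\ :=\ \sum_{x\in X}\sum_{c\in F^0_x}D(x,c)\,.
\]
Thus $Z_0$ is a fractional solution with $|Z_0|/N$ centers and cost $V/N$.

\paragraph{States and moves.}
A \emph{state} consists of a multiset $C$ of open centers, a set $Z\subseteq Z_0$ of remaining
tokens, and for each $x\in X$ a set $F_x\subseteq Z$ of size $m_x\le N$. Let $b_x$ be the distance
from $x$ to $C$. When $C=\emptyset$, let $b_x:=M$, where $M$ exceeds both
$\rho\max_{x\in X,c\in\cY}D(x,c)$ and the initial value of the potential in use (that value will
not depend on $M$). Every state must satisfy two properties.
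\begin{enumerate}[label=(S\arabic*),itemsep=0ex]
\item\label{s:prefix} If $c\in F_x$, $h\in Z$, and $D(x,h)<D(x,c)$, then $h\in F_x$.
\item\label{s:backup} If $c\in F_x$, then $\rho D(x,c)\le b_x$.
\end{enumerate}
The initial state has $C=\emptyset$, $Z=Z_0$, and $F_x=F_x^0$.

A \emph{move} is a pair $(h,R)$ with $h\in Z\cup\{\bot\}$ and $\emptyset\ne R\subseteq Z$. The
symbol $\bot$ means that nothing is opened, and $D(x,\bot):=\infty$. The move adds the location of
$h$ to $C$, so that $b_x$ becomes $b_x':=\min\{b_x,D(x,h)\}$. It also deletes $R$ from $Z$, and
replaces $F_x$ with $\{c\in F_x\setminus R:\rho D(x,c)\le b'_x\}$. Moves preserve \ref{s:prefix}
and \ref{s:backup}.

\paragraph{Potential.}
Each point has $N$ slots. A slot holding a token costs $\rho$ times the distance to that token,
and an empty slot costs $b_x$. Given $\beta\ge0$, define
\begin{equation}
  P_x\ :=\ \rho\sum_{c\in F_x}D(x,c)+(N-m_x)b_x\,,\qquad
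  \omega_x\ :=\ e^{3\beta m_x}\,,\qquad
  \Phi\ :=\ \sum_{x\in X}\omega_xP_x\,.
  \label{eq:P}
\end{equation}
The weights $\omega_x$ will be close to $1$, and serve only to create a little slack. The
\emph{gain} from opening $h$, and the \emph{loss} from then deleting a token $c$, are
\begin{align*}
  \Gamma(h)&:=\sum_{x\in X}\omega_xg_x(h)\,,
  & g_x(h)&:=\sum_{c\in F_x}[\rho D(x,c)-D(x,h)]_++(N-m_x)[b_x-D(x,h)]_+\,,\\
  L_c(h)&:=\sum_{x:\,c\in F_x}\omega_x\ell_{x,c}(h)\,,
  &\ell_{x,c}(h)&:=\bigl[\min\{b_x,D(x,h)\}-\rho D(x,c)\bigr]_+\,.
\end{align*}
Note that $\Gamma(\bot)=0$, and that $L_h(h)=0$ for $h\in Z$. The method, shown in
Figure~\ref{fig:alg}, adds to $\Phi$ a slowly growing penalty on the size $s:=N|C|+|Z|$.

\begin{figure}[t]
\begin{framed}
{\centering\textbf{Algorithm} \look\par}
\begin{itemize}[leftmargin=*,itemsep=0ex]
\item[] \textbf{Input}: points $X$, integer $N$, tokens $Z_0$ with $V>0$, accuracy $\veps\in(0,1]$.
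\item[] Set $\beta:=\veps/(3N)$ and $J:=\lceil N/(1-e^{-\beta})\rceil$, and define
  \[
    \Psi\ :=\ \Phi+G(s)\,,\qquad G(s)\ :=\ \veps V\exp\bigl(\beta(s-|Z_0|)/J\bigr)\,.
  \]
\item[] Starting from the initial state, while $Z\neq\emptyset$:
  \begin{itemize}[itemsep=0ex]
  \item[$\bullet$] For $h\in Z\cup\{\bot\}$ and $j\in[|Z|]$, let $R_{h,j}$ consist of $j$ tokens
    $c\in Z$ with smallest $L_c(h)$.
  \item[$\bullet$] Perform the move $(h,R_{h,j})$ which leaves $\Psi$ smallest.
  \end{itemize}
\item[] \textbf{Output}: $C$.
\end{itemize}
\vspace{-3mm}
\end{framed}
\caption{Greedy algorithm with a fractional lookahead.}
\label{fig:alg}
\end{figure}

All the geometry enters through one condition. Since a center is worth $N$ tokens, opening every
token once must be paid for by deleting every token $N$ times. The condition says that the gains
cover the losses in this exchange.

\begin{condition}
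\label{cond}
For each $c\in Z$ there is a list $h_{c,1},\dots,h_{c,N}\in Z\cup\{\bot\}$, in which only $\bot$
may repeat, such that
\[
  \sum_{c\in Z}\sum_{t=1}^NL_c(h_{c,t})\ \le\ \sum_{h\in Z}\Gamma(h)\,.
\]
\end{condition}

\begin{theorem}
\label{thm:greedy}
If Condition~\ref{cond} holds in every state, then \look stops within $|Z_0|$ rounds, and its
output satisfies
\[
  \phi_X(C)\ \le\ (\rho+5\veps)\frac VN
  \qquad\text{and}\qquad
  |C|\ \le\ \frac{|Z_0|}N+\frac{27N^2}{\veps^2}\ln\frac7\veps\,.
\]
\end{theorem}

When $V=0$, the algorithm is not needed: each point has $N$ tokens at its own location, so opening
these locations meets both bounds. The proof of Theorem~\ref{thm:greedy} rests on two lemmas.

\begin{lemma}
\label{lem:move}
A move $(h,R)$ increases $\Phi$ by at most $-\Gamma(h)+e^{-3\beta}\sum_{c\in R}L_c(h)$.
\end{lemma}
\begin{proof}
Use primes for values after the move. By \ref{s:backup}, the slot of a token
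$c\in F_x\setminus R$ now costs
\[
  \min\{\rho D(x,c),b'_x\}\ =\ \rho D(x,c)-[\rho D(x,c)-D(x,h)]_+\,.
\]
The slot of a token $c\in F_x\cap R$ costs $b_x'$, which is the same expression plus
$\ell_{x,c}(h)$. A slot which was already empty costs $b_x-[b_x-D(x,h)]_+$. Therefore
\[
  P'_x\ =\ \bigl(P_x-g_x(h)\bigr)+\sum_{c\in F_x\cap R}\ell_{x,c}(h)\,,
\]
and both terms are nonnegative. Always $\omega_x'\le\omega_x$, and
$\omega'_x\le e^{-3\beta}\omega_x$ when $F_x\cap R\ne\emptyset$. Multiplying by $\omega'_x$ and
summing over $x$ gives the bound.
\end{proof}

\begin{lemma}
\label{lem:price}
Suppose $Z\ne\emptyset$ and Condition~\ref{cond} holds, and give each $c\in Z$ a price
$\pi_c\ge0$. Then either $L_c(\bot)\le\pi_c$ for some $c\in Z$, or some $h\in Z$ satisfies
\begin{equation}
  \Gamma(h)+\sum_{c\in Z}[\pi_c-L_c(h)]_+\ \ge\ N\pi_h\,.
  \label{eq:price}
\end{equation}
\end{lemma}
\begin{proof}
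Suppose $L_c(\bot)>\pi_c$ for every $c$. Since no token repeats within a list,
\[
  \sum_{h\in Z}[\pi_c-L_c(h)]_+\ \ge\ \sum_{t=1}^N\bigl(\pi_c-L_c(h_{c,t})\bigr)\,.
\]
Summing over $c$ and applying Condition~\ref{cond} gives the sum of \eqref{eq:price} over all
$h\in Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:greedy}]
Every round deletes a token, which bounds the number of rounds. The main step is to show that some
candidate move does not increase $\Psi$.

Let $s$ be the current size and $\lambda:=G'(s)$. On $[s-J,s+J]$, the derivative of $G$ lies
between $\lambda e^{-\beta}$ and $\lambda e^\beta$. Apply Lemma~\ref{lem:price} with every price
equal to $\pi:=\lambda e^\beta$. If $L_c(\bot)\le\pi$ for some $c$, then by Lemma~\ref{lem:move}
the move $(\bot,R_{\bot,1})$ increases $\Psi$ by at most $e^{-3\beta}\pi-\lambda e^{-\beta}\le0$.

Otherwise take $h$ satisfying \eqref{eq:price}. Let $R:=\{c\in Z:L_c(h)\le\pi\}$ and $K:=|R|$.
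Then $h\in R$, $R=R_{h,K}$, and
\[
  \sum_{c\in R}L_c(h)\ \le\ \Gamma(h)+(K-N)\pi\,.
\]
Recalling that $J\ge N$, there are three cases.
\begin{itemize}
\item If $K\le N$, the move $(h,R)$ increases $\Psi$ by at most
  $-\Gamma(h)+\sum_{c\in R}L_c(h)+(N-K)\pi\le0$.
\item If $N<K\le J$, the same move increases $\Psi$ by at most
  \[
    -\Gamma(h)+e^{-3\beta}\bigl(\Gamma(h)+(K-N)\pi\bigr)-(K-N)\lambda e^{-\beta}\ \le\ 0\,.
  \]
\item If $K>J$, the move $(h,R_{h,J})$ increases $\Psi$ by at most
  \[
    e^{-3\beta}J\pi-(J-N)\lambda e^{-\beta}
    \ =\ \lambda e^{-\beta}\bigl(N-J(1-e^{-\beta})\bigr)\ \le\ 0\,.
  \]
\end{itemize}

So $\Psi$ never exceeds its initial value $(\rho e^\veps+\veps)V\le(\rho+5\veps)V\le7V$. At
termination every $F_x$ is empty and $\Phi=N\sum_xb_x$. By the choice of $M$, the set $C$ is
nonempty, so $\Phi=N\phi_X(C)$ and the cost bound follows. Finally, $G(N|C|)\le7V$ means
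$N|C|-|Z_0|\le(J/\beta)\ln(7/\veps)$, and the size bound follows from $J\le3N/\beta$.
\end{proof}

\section{Euclidean clustering problems}
\label{sec:euclid}

\begin{theorem}
\label{thm:main}
Fix $\veps>0$. Given a Euclidean $k$-medians instance with $\cY$ finite or $\cY=\bbR^d$, a
randomized algorithm with expected polynomial running time returns $C\subseteq\cY$ with
\[
  |C|\ \le\ k\qquad\text{and}\qquad\phi_X(C)\ \le\ (14/9+\veps)\,\opt_k\,.
\]
\end{theorem}

In view of Theorem~\ref{thm:greedy}, the work lies in the following statement.

\begin{lemma}
\label{lem:cond}
In Euclidean space, Condition~\ref{cond} holds in every state and for every $\beta\ge0$.
\end{lemma}

\subsection{Replacing a token by nomination}

Suppose a point $x$ uses a token $c$, and nominates another of its tokens $h$ as a replacement.
It will be charged an amount depending only on $v:=c-x$ and $v':=h-x$, whether or not its nominee
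is selected. With $a:=\|v\|$ and $a':=\|v'\|$, define
\begin{align*}
  w(a,a')&\ :=\ \min\Bigl\{\frac9{50a},\ \frac2{5a'}\Bigr\}\,,\\
  S(v,v')&\ :=\ \frac{25}{12}a^2+\frac43a'^2-\frac53\ip v{v'}\,,\\
  f(v,v')&\ :=\ w(a,a')\,S(v,v')+\frac1{4w(a,a')}-\rho a\,,
\end{align*}
where $1/0:=\infty$ inside the minimum, and $f(0,0):=0$. In addition to the \emph{charge} $f$,
there is a \emph{correction}
\[
  E(a,r)\ :=\ \Bigl[\frac a6-\frac{9r^2}{50a}\Bigr]_+\,,\qquad E(0,r)\ :=\ 0\,,
\]
which is paid when the selected replacement is at distance $r$ from $x$. It vanishes unless
$r<a$, so by \ref{s:prefix} only the tokens of $F_x$ can trigger it.

The first lemma says that the charges and corrections pay for some nominee.

\begin{lemma}
\label{lem:nominate}
Let $c\in\bbR^d$, and let $B$ be a finite nonempty collection of points. Give each $x\in B$ a
weight $\omega_x>0$ and a nominee $\nu_x\in\bbR^d$, and set $a_x:=D(x,c)$. Then some
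$h\in\{\nu_x:x\in B\}$ satisfies
\[
  \sum_{x\in B}\omega_x\bigl[D(x,h)-\rho a_x\bigr]_+
  \ \le\ \sum_{x\in B}\omega_x\Bigl(f(c-x,\nu_x-x)+E\bigl(a_x,D(x,h)\bigr)\Bigr)\,.
\]
\end{lemma}
\begin{proof}
The first step is a quadratic upper bound. For $a,r\ge0$ and any finite $w$ with
$0<w\le9/(50a)$,
\begin{equation}
  [r-\rho a]_+\ \le\ wr^2+\frac1{4w}-\rho a+E(a,r)\,.
  \label{eq:major}
\end{equation}
If $r\ge\rho a$, this follows from $wr^2+1/(4w)\ge r$. If $r<\rho a$, then $wr^2+1/(4w)$ is
decreasing in $w$ for $w\le1/(2r)$, and $1/(2r)>9/(28a)>9/(50a)$. It therefore suffices to take
$w=9/(50a)$, where the right side equals $9r^2/(50a)-a/6+E(a,r)\ge0$.

Next set $p_x:=x-c$, $q_x:=\nu_x-c$, and $S_x:=S(c-x,\nu_x-x)$. Expanding the squares shows that
\begin{equation}
  S_x\ =\ \|p_x\|^2+\|q_x\|^2+\frac34\Bigl\|p_x-\frac23q_x\Bigr\|^2\,.
  \label{eq:S}
\end{equation}
In particular $S_x\ge a_x^2$, so \eqref{eq:major} with $r=a_x$ shows that every charge is
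nonnegative. If $x=\nu_x=c$ for some $x\in B$, then $h=c$ makes the left side of the claim zero,
and the proof is complete.

Otherwise every $w_x:=w(a_x,D(x,\nu_x))$ is finite. Draw $x$ and $z$ independently from $B$, with
probabilities proportional to $\omega_xw_x$. Let $\bar p:=\bbE p_x$ and $\bar q:=\bbE q_x$. Then
\[
  -2\ip{\bar p}{\bar q}
  \ =\ \frac34\Bigl\|\bar p-\frac23\bar q\Bigr\|^2-\frac34\Bigl\|\bar p+\frac23\bar q\Bigr\|^2
  \ \le\ \frac34\,\bbE\Bigl\|p_x-\frac23q_x\Bigr\|^2
\]
by Jensen's inequality. Together with \eqref{eq:S}, this gives
\[
  \bbE\,D(x,\nu_z)^2\ =\ \bbE\|p_x\|^2+\bbE\|q_x\|^2-2\ip{\bar p}{\bar q}\ \le\ \bbE S_x\,.
\]
Hence some $h=\nu_z$ satisfies $\sum_x\omega_xw_xD(x,h)^2\le\sum_x\omega_xw_xS_x$. To finish,
apply \eqref{eq:major} with $(a,r,w)=(a_x,D(x,h),w_x)$, multiply by $\omega_x$, and sum over $x$.
\end{proof}

The second lemma says that each point can afford its charges and corrections out of the gains from
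its own tokens. Its proof is in Section~\ref{sec:balance}.

\begin{lemma}
\label{lem:balance}
For any $v_1,\dots,v_m\in\bbR^d$ with lengths $a_1,\dots,a_m$,
\[
  \sum_{i,j\in[m]}\bigl(f(v_i,v_j)+E(a_i,a_j)\bigr)\ \le\ \sum_{i,j\in[m]}[\rho a_i-a_j]_+\,.
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:cond}]
Fix $c\in Z$, and let $X_c:=\{x:c\in F_x\}$. The list of $c$ is built one entry at a time. At step
$t\in[N]$, call $x\in X_c$ \emph{active} if $m_x\ge t$. If no point is active, set
$h_{c,t}:=\bot$. Otherwise, each active $x$ nominates a token $h\in F_x$ which is not yet on the
list and has smallest charge $f(c-x,h-x)$. Then $h_{c,t}$ is the nominee provided by
Lemma~\ref{lem:nominate} for the active points. No token is repeated.

At step $t$ the list holds at most $t-1$ tokens. Thus an active $x$ does have a nominee, and its
charge is at most the $t$-th smallest of the numbers $f(c-x,h-x)$ with $h\in F_x$. Over the steps
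$t=1,\dots,m_x$, the charges of $x$ therefore sum to at most $\sum_{h\in F_x}f(c-x,h-x)$. Its
corrections sum to at most $\sum_{h\in F_x}E(D(x,c),D(x,h))$, because only tokens of $F_x$ trigger
a correction, and each is listed at most once.

For an active point, use $\ell_{x,c}(h)\le[D(x,h)-\rho D(x,c)]_+$. In each of the $N-m_x$ steps
where $x$ is inactive, use $\ell_{x,c}(h)\le b_x-\rho D(x,c)$, which holds by \ref{s:backup}.
Summing over $t$ and then over $c$ gives
\[
  \sum_{c\in Z}\sum_{t=1}^NL_c(h_{c,t})\ \le\ \sum_{x\in X}\omega_xT_x\,,
\]
where
\[
  T_x\ :=\ \sum_{c,h\in F_x}\Bigl(f(c-x,h-x)+E\bigl(D(x,c),D(x,h)\bigr)\Bigr)
  +(N-m_x)\sum_{c\in F_x}\bigl(b_x-\rho D(x,c)\bigr)\,.
\]
By Lemma~\ref{lem:balance} and $\rho\ge1$,
\[
  T_x\ \le\ \sum_{c,h\in F_x}[\rho D(x,c)-D(x,h)]_++(N-m_x)\sum_{h\in F_x}[b_x-D(x,h)]_+
  \ =\ \sum_{h\in F_x}g_x(h)\,.
\]
Since $g_x\ge0$, it follows that $\sum_x\omega_xT_x\le\sum_{h\in Z}\Gamma(h)$.
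\end{proof}

\subsection{Balancing charges against gains}
\label{sec:balance}

\begin{proof}[Proof of Lemma~\ref{lem:balance}]
For $v,v'$ with lengths $a,a'$, define $\kappa(v,v'):=\ip v{v'}/(a+a')$, with $\kappa(0,0):=0$.
This kernel is positive semidefinite, and in particular
\[
  \sum_{i,j}\kappa(v_i,v_j)\ =\ \int_0^\infty\Bigl\|\sum_ie^{-ua_i}v_i\Bigr\|^2\,du\ \ge\ 0\,.
\]
It therefore suffices to prove the following for all $v,v'$, and then sum over ordered pairs:
\begin{equation}
  f(v,v')+E(a,a')+f(v',v)+E(a',a)+\frac54\kappa(v,v')
  \ \le\ [\rho a-a']_++[\rho a'-a]_+\,.
  \label{eq:pair}
\end{equation}
This is trivial for $v=v'=0$. Both sides are symmetric and positively homogeneous of degree one,
so assume $a'=1$ and $a=r\in[0,1]$. Set $\xi:=\ip v{v'}$, so that $|\xi|\le r$. The right side of
\eqref{eq:pair} equals $\frac{14}9-r$ for $r\le\frac9{14}$, and $\frac59(1+r)$ for
$r\ge\frac9{14}$.

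On the left side, $E(r,1)=0$ and $w(1,r)=9/50$, and direct substitution gives
\begin{align*}
  f(v',v)+E(1,r)&\ =\ \frac38+\max\Bigl\{\frac{3r^2}{50},\ \frac{6r^2}{25}-\frac16\Bigr\}
     -\frac{3\xi}{10}\,,\\
  f(v,v')&\ =\ \begin{cases}
    \dfrac{139}{120}+\dfrac{5r^2}6-\dfrac{14r}9-\dfrac{2\xi}3&\text{if }r\le9/20\,,\\[2ex]
    \dfrac{5r}{24}+\dfrac6{25r}-\dfrac{3\xi}{10r}&\text{if }r\ge9/20\,.
  \end{cases}
\end{align*}

\emph{Case $r\le9/20$.} The maximum above is $3r^2/50$, so the left side of \eqref{eq:pair} is at
most
\[
  \frac{23}{15}-\frac{14r}9+r\,U(r)\,,\qquad
  U(r)\ :=\ \frac{67r}{75}+\Bigl|\frac5{4(1+r)}-\frac{29}{30}\Bigr|\,.
\]
Since $\frac{23}{15}<\frac{14}9$, it is enough to show $U(r)\le\frac59$. The function $U$ is the
larger of two functions, one for each sign of the absolute value. The first is convex and the
second is increasing, so $U$ is maximized at an endpoint. Finally, $U(0)<0.29$ and
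$U(9/20)<0.51$.

\emph{Case $r\ge9/20$.} The left side of \eqref{eq:pair} is at most $H(r)+|\mu(r)|$, where
\[
  H(r):=\frac38+\frac{5r}{24}+\frac6{25r}
    +\max\Bigl\{\frac{3r^2}{50},\ \frac{6r^2}{25}-\frac16\Bigr\}\,,\qquad
  \mu(r):=\frac{3(1+r)}{10}-\frac{5r}{4(1+r)}\,.
\]
Both functions are convex. Moreover $\mu$ is decreasing on $[0,1]$, with
$\mu(\frac9{14})=\frac{69}{140}-\frac{45}{92}>0$ and $|\mu'|\le\frac16$ on $[\frac9{14},1]$.
Hence $|\mu|\le\bar\mu$, where
\[
  \bar\mu(r)\ :=\ \begin{cases}
    \mu(r)&\text{if }\frac9{20}\le r\le\frac9{14}\,,\\
    \mu(\frac9{14})+\frac16(r-\frac9{14})&\text{if }\frac9{14}\le r\le1\,.
  \end{cases}
\]
On each of these two intervals, $H+\bar\mu$ is convex and the right side of \eqref{eq:pair} is
linear. It remains to compare the endpoints:
\[
  \begin{array}{c|ccc}
    r&H(r)&\bar\mu(r)&\text{right side of \eqref{eq:pair}}\\\hline
    9/20&<1.0143&<0.0471&>1.1055\\
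    9/14&<0.9071&<0.0038&>0.9126\\
    1&<0.8967&<0.0633&>1.1111
  \end{array}
\]
In each row the first two bounds sum to less than the third.
\end{proof}

\subsection{Guarantees with \texorpdfstring{$k$}{k} or more centers}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:candidates}, it suffices to consider finite $\cY$. Fix a small $\eta>0$. The
quoted theorems concern rational metrics, so let $D'$ round every distance up to a multiple of
some rational $\delta>0$. Then $D'$ satisfies the triangle inequality, and $\delta$ can be chosen,
with polynomially many bits, so that $D\le D'\le(1+\eta)D$.

Solve the standard linear program \eqref{eq:lp} for $D'$. Its value satisfies
$\Lambda\le(1+\eta)\opt_k$. Theorem~\ref{thm:grid} converts the solution into at most $Nk+3$
tokens, where $N$ depends only on $\eta$, with $\bbE V/N\le(1+\eta)\Lambda$; measuring $V$ with
$D$ instead of $D'$ only decreases it. Repeat the conversion until $V/N\le(1+2\eta)\Lambda$. By
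Markov's inequality, this takes $\cO(1/\eta)$ trials in expectation.

Now run \look with accuracy $\eta$. By Theorem~\ref{thm:greedy} and Lemma~\ref{lem:cond}, it
returns $k+\cO_\eta(1)$ centers with
\[
  \phi_X(C)\ \le\ (\rho+5\eta)(1+2\eta)\Lambda\ \le\ (\rho+\cO(\eta))\opt_k\,.
\]
The same approximation factor, up to another $1+\eta$, holds for $D'$. This argument applies
equally after deleting any candidates from $\cY$, since the instance remains Euclidean.
Theorem~\ref{thm:ls} therefore removes the surplus centers, and taking $\eta$ to be a small multiple
of $\veps$ completes the proof.
\end{proof}

Using this solution to initialize plain greedy selection gives a trade-off for every larger budget.

\begin{corollary}
\label{cor:bi}
For fixed $\veps>0$ and any integer $t\ge0$, at most $k+t$ centers with cost at most
$(1+\frac59e^{-t/k}+\veps)\opt_k$ can be found in expected polynomial time.
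\end{corollary}
\begin{proof}
Again take $\cY$ finite. Start from the centers of Theorem~\ref{thm:main}, and $t$ times add the
candidate which most reduces $\phi_X$. As in \citet{HT16}, one of the $k$ optimal centers reduces
the cost by at least $(\phi_X(C)-\opt_k)/k$. So each addition multiplies the excess over $\opt_k$
by at most $1-1/k$.
\end{proof}

\subsection{Facility location}

Lemma~\ref{lem:price} allows unequal prices, and so it also handles opening costs.

\begin{theorem}
\label{thm:ufl}
Euclidean facility location has a deterministic polynomial-time $1.38$-approximation.
\end{theorem}
\begin{proof}
Let $\opt$ be the optimal value. By trying every possibility for the largest opening cost in an
optimal solution, and discarding costlier candidates, assume $o_c\le\opt$ for all $c\in\cY$. Solve
the standard relaxation, which is \eqref{eq:lp} with $\sum_co_cy_c$ added to the objective and the
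bound $k$ dropped. Round each $y_c$ up to a multiple of $1/N$, where $N:=10^5|\cY|$, and split the
result into tokens $Z_0$. The fractional opening cost $O:=\sum_{c\in Z_0}o_c/N$ then satisfies
$O+V/N\le(1+10^{-5})\opt$.

Set $\beta:=0$, $\sigma:=1.4622$, and $\pi_c:=\sigma o_c$, and use the potential
\[
  \Phi+N\sum_{c\in C}\pi_c+\sum_{c\in Z}\pi_c\,.
\]
While $Z\neq\emptyset$, apply Lemmas~\ref{lem:price} and~\ref{lem:cond}. If $L_c(\bot)\le\pi_c$ for
some $c$, perform the move $(\bot,\{c\})$. Otherwise take $h$ satisfying \eqref{eq:price}, and
perform $(h,\{c\in Z:L_c(h)\le\pi_c\})$, which deletes at least $h$. By Lemma~\ref{lem:move},
neither move increases the potential. The final $C$ is therefore nonempty, and
\[
  \sigma\sum_{c\in C}o_c+\phi_X(C)\ \le\ \sigma O+\rho V/N\,.
\]
Theorem~\ref{thm:augment} extends $C$ to a solution of total cost at most
$(1+\ln\sigma)O+(1+\frac5{9\sigma})V/N$. Both coefficients are below $1.37995$, so the cost is at
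most $1.38\,\opt$.
\end{proof}

\appendix

\section{Technical tools}
\label{app:tools}

The standard linear program for $k$-medians, with a metric $D'$ and a finite $\cY$, is
\begin{equation}
  \min\ \sum_{x\in X}\sum_{c\in\cY}u_{xc}D'(x,c)
  \quad\text{subject to}\quad
  \sum_{c\in\cY}u_{xc}=1,\quad0\le u_{xc}\le y_c\le1,\quad\sum_{c\in\cY}y_c\le k\,.
  \label{eq:lp}
\end{equation}
The next three theorems are quoted. The first is restated in terms of tokens; a similar statement
is due to \citet{BGH26b}.

\begin{theorem}[{\citealp[Section 3]{OAI26}}]
\label{thm:grid}
For every $\eta>0$ there are an integer $N$ and a randomized procedure, running in expected
polynomial time, with the following property. Given a finite rational metric and a rational
feasible solution of \eqref{eq:lp} with cost $\Lambda$, it returns tokens $Z_0$ with
$N\le|Z_0|\le Nk+3$. If $V$ is the total distance from the points to their $N$ nearest tokens, then
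$\bbE V/N\le(1+\eta)\Lambda$.
\end{theorem}

\begin{theorem}[{\citealp[Theorem 4]{LS16}}]
\label{thm:ls}
Fix $\alpha>1$, $\eta>0$, and an integer $j\ge1$. Consider a metric $k$-medians instance. Suppose
that on this instance, and on every instance obtained by deleting candidate centers, a subroutine
returns at most $k+j$ centers with cost at most $\alpha$ times the optimal cost of $k$ centers.
Then at most $k$ centers with cost at most $(\alpha+\eta)\opt_k$ can be found with polynomially many
calls to the subroutine and polynomial additional time.
\end{theorem}

\begin{theorem}[\citealp{CG05,MYZ06}; in the form given by \citealp{HMM26}]
\label{thm:augment}
Consider a fractional solution of a facility location instance, with opening cost $O$ and
connection cost $W$. Suppose $\sigma\ge1$, $\gamma\ge1$, and a nonempty $C\subseteq\cY$ satisfy
$\sigma\sum_{c\in C}o_c+\phi_X(C)\le\sigma O+\gamma W$. Then greedy augmentation extends $C$, in
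polynomial time, to a solution of total cost at most
$(1+\ln\sigma)O+(1+(\gamma-1)/\sigma)W$.
\end{theorem}

The last tool reduces $\cY=\bbR^d$ to a finite set. It is the enumerative form of the stochastic
gradient construction of \citet{HT16}, and a proof is included for completeness.

\begin{lemma}
\label{lem:candidates}
For $\veps\in(0,1)$, one can list $n^{\cO(1/\veps^2)}$ points such that, for every nonempty
$A\subseteq X$, some listed $z$ has $\phi_A(\{z\})\le(1+\veps)\min_{y\in\bbR^d}\phi_A(\{y\})$.
\end{lemma}
\begin{proof}
Let $T:=\lceil16/\veps^2\rceil$. For all $z_1,x',x_1,\dots,x_T\in X$ and all integers
$0\le j\le\log_2n$, set $\delta:=2^{-j}D(z_1,x')$ and list the iterates
\[
  z_{i+1}\ :=\ z_i-\delta u_i/\sqrt T\,,
\]
together with $z_1$. Here $u_i$ is the unit vector in direction $z_i-x_i$, or zero if $z_i=x_i$.

Given $A$, let $y$ be a minimizer and $r:=\phi_A(\{y\})/|A|$. If $r=0$, then $y\in X$ is listed.
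Otherwise choose $z_1\in A$ with $D(z_1,y)\le r$, and let $x'\in A$ be farthest from $z_1$. The
average $\phi_A(\{z_1\})/|A|$ lies in $[r,2r]$ and also in $[D(z_1,x')/n,\,D(z_1,x')]$, so some $j$
gives $r\le\delta\le4r$. Draw $x_1,\dots,x_T$ independently and uniformly from $A$. Since
$\ip{u_i}{z_i-y}\ge D(z_i,x_i)-D(y,x_i)$,
\[
  \|z_{i+1}-y\|^2\ \le\ \|z_i-y\|^2
  -\frac{2\delta}{\sqrt T}\bigl(D(z_i,x_i)-D(y,x_i)\bigr)+\frac{\delta^2}T\,.
\]
Summing over $i$, taking expectations, and using $\|z_1-y\|\le\delta$ gives
\[
  \frac1T\sum_{i=1}^T\frac{\bbE\,\phi_A(\{z_i\})}{|A|}-r\ \le\ \frac\delta{\sqrt T}\ \le\ \veps r\,.
\]
So some listed iterate has the required cost.
\end{proof}

\end{document}
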